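\documentclass[twoside,11pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb, enumerate}
\usepackage[top=30mm,right=30mm,bottom=30mm,left=30mm]{geometry}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\title{On the verbal width of groups of finite rank and of adelic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E18, 20F10, 20D60}

\begin{abstract}
We answer two questions, of N. Nikolov and of L. Pyber, on the width of words in profinite groups. We prove that the width of a word $w$ in a finite group is bounded in terms of $w$ and the rank of the group, and that every verbal subgroup of a finitely generated closed subgroup of $\prod_p\GL_n(\Z_p)$ is closed. It follows that in these groups the order of a verbal subgroup is polynomially bounded in terms of the number of values of the word.
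\end{abstract}
\maketitle

\section{Introduction}
A theorem of V. Roman'kov \cite{Ro} asserts that every word has finite width in a virtually polycyclic group. Here, for a word $w$ in $k$ variables and a group $G$, we set
\begin{align*}
G_w:=\{w(g_1,\hdots,g_k)^{\pm1}\text{ : }g_1,\hdots,g_k\in G\}\quad\text{and}\quad w(G):=\langle G_w\rangle,
\end{align*}
and $w$ has \emph{width at most $f$} in $G$ if $w(G)=G_w^{\ast f}$, the set of products of $f$ elements of $G_w$. If $G$ is profinite, then $w(G)$ is closed precisely when $w$ has finite width in $G$. By compactness, the width is then the maximum of the widths in the finite continuous quotients of $G$ (see \cite[Section 4]{Ni}).

Nikolov and D. Segal \cite{NS1,NS2} proved that the width of $w$ in a finite $d$-generator group is bounded in terms of $w$ and $d$ when $w$ is a non-commutator word or a lower central word. This does not extend to all words: Roman'kov \cite{Ro} found a finitely generated pro-$p$ group whose second derived subgroup is not closed. So a theorem for arbitrary words has to restrict the groups, and two classes have been proposed.

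The first is defined by rank. The \emph{rank} of a finite group is the least $r$ such that all of its subgroups can be generated by $r$ elements, and a profinite group has rank at most $r$ if all of its finite continuous quotients do. A. Jaikin-Zapirain \cite{JZ} proved that every word has finite width in a compact $p$-adic analytic group. Nikolov asks in \cite[Section 4]{Ni} whether this width is bounded by a function of the word and the rank alone. Our first main result shows that it is.

\begin{Theorem}\label{RankTheorem} For every word $w$ and every positive integer $r$, there is an integer $f=f(w,r)$ such that $w$ has width at most $f$ in every finite or profinite group of rank at most $r$.\end{Theorem}

This is more than was asked, since any number of primes may be involved. In particular, all verbal subgroups of a profinite group of finite rank are closed.

The second class consists of the \emph{adelic} groups, that is, the closed subgroups of $\prod_p\GL_n(\Z_p)$, the product being over all primes. These need not have finite rank, even when they are finitely generated. Pyber asked whether every verbal subgroup of a finitely generated adelic group is closed (see \cite[Section 4]{Ni}). Segal \cite{Se2} proved this under the additional hypothesis that every open subgroup has finite abelianization. Our next result answers Pyber's question in general, with a uniform bound.

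\begin{Theorem}\label{AdelicTheorem} For every word $w$ and all positive integers $n$ and $d$, there is an integer $f=f(w,n,d)$ such that $w$ has width at most $f$ in every $d$-generator subgroup of $\GL_n(\Z/m\Z)$, for every $m$. Hence $w$ has width at most $f$ in every $d$-generator closed subgroup $G$ of $\prod_p\GL_n(\Z_p)$, and $w(G)$ is closed.\end{Theorem}

The dependence on $d$ cannot be removed, even for $n=2$ and $w=[x,y]$. Indeed, the free group on $d$ generators in the variety of $Q_8$ embeds in a finite direct power of $Q_8$, and hence in $\GL_2(\Z/m\Z)$ for some $m$. Its derived subgroup has order $2^{d(d-1)/2}$, while it contains at most $2^{2d}$ commutators.

The plan of the proofs has a parallel in the work of R. Guralnick and G. Tracey \cite{GT} on Engel commutators. They pass to the stable term of the subnormal series $G\geq[G,x]\geq[G,x,x]\geq\hdots$, show that the commutators $[g,x,\hdots,x]$ generate it, and treat what is left by a nilpotency theorem. We do the same with the series $G\geq w(G)\geq w(w(G))\geq\hdots$. The stable term is a subgroup $D$ with $D=w(D)$, and we show that it is covered by products of boundedly many $w$-values. The zipper lemma used in \cite{GT} does not bound the number of generators; at this step we use \cite{NS2}. One further reduction then leaves a group satisfying a law, and Theorems \ref{RankTheorem} and \ref{AdelicTheorem} are deduced from the following result.

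\begin{Theorem}\label{LawTheorem} Let $w$ be a word, let $u$ be a non-trivial word, and let $r$ be a positive integer. Then the width of $w$ in a finite group of rank at most $r$ satisfying the law $u=1$ is bounded in terms of $w$, $u$ and $r$.\end{Theorem}

To prove Theorem \ref{LawTheorem}, we represent all of these groups, up to small errors, on quotients of a single Noetherian module. This allows us to compare their $w$-values with those of a single virtually nilpotent group, to which Roman'kov's theorem applies. The representations come from R. Swan's proof \cite{Sw} that polycyclic groups are linear over $\Z$. The idea of first factoring out the elements $w(\mathbf{g})^{-1}w(\mathbf{g}\mathbf{q})$ is standard in the study of verbal width (see \cite{Se}).

We also obtain a strong form of conciseness.

\begin{Corollary}\label{ConciseCor} Let $G$ be a subgroup of a profinite group of rank at most $r$ [respectively, a $d$-generator subgroup of $\prod_p\GL_n(\Z_p)$], and suppose that $G_w$ is finite. Then $|w(G)|\le|G_w|^f$, where $f$ is as in Theorem \ref{RankTheorem} [resp. Theorem \ref{AdelicTheorem}].\end{Corollary}

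Throughout, $G'$ and $\gamma_j(G)$ denote the derived subgroup and the terms of the lower central series of $G$. If $G$ acts on $A$, then $[A,_cG]:=[A,G,\hdots,G]$, with $G$ appearing $c$ times. A finite group is \emph{semisimple} if it is a direct product of non-abelian simple groups. Within a proof, \emph{bounded} means bounded above in terms of the words and integers that are fixed in the statement being proved. A subset of $G$ is \emph{short} if it lies in $G_w^{\ast f}$ for a bounded $f$.

Finally, we note that our proofs depend on the classification of finite simple groups, through \cite{Jo}, \cite{LS}, \cite{NS1} and \cite{NS2}.

\section{Proofs of Theorems \ref{RankTheorem} and \ref{AdelicTheorem}; and Corollary \ref{ConciseCor}}
In this section we deduce the main results from Theorem \ref{LawTheorem}. Conjugates of short elements are short, and so $[x,y]=(y^{-1})^xy$ is short whenever $y$ is. Also, if $L$ is a short normal subgroup of $G$ and $w$ has bounded width in $G/L$, then $w$ has bounded width in $G$. We will use these remarks without comment, together with the following standard facts.

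\begin{Lemma}\label{TrLemma} Let $G$ be a finite group.
\begin{enumerate}[(i)]
\item If $L$ is a nilpotent subgroup generated by boundedly many short elements, then $L'$ is short.
\item If $T\unlhd G$ and $w$ has width at most $f$ in $G/T$, then $w$ has width at most $3f|T|$ in $G$.
\end{enumerate}
\end{Lemma}
\begin{proof} If $L=\langle y_1,\hdots,y_s\rangle$ is nilpotent, then every element of $L'$ has the form $[x_1,y_1]\cdots[x_s,y_s]$ with $x_i\in L$ (see \cite[Section 1]{NS2}). This gives (i).

For (ii), set $X:=G_w^{\ast f}$ and $t:=|T|$. Then $w(G)\subseteq XT$, so $|w(G)|\le t|X|$. Suppose that some element of $w(G)$ has length $3t$ with respect to $X$, and choose $g_i\in w(G)$ of length $3i$ for $0\le i\le t$. Then the $t+1$ sets $g_iX$ are pairwise disjoint, a contradiction.
\end{proof}

The next lemma deals with the stable term.

\begin{Lemma}\label{StableLemma} Let $w$ be a non-trivial commutator word, and let $D$ be a finite $d$-generator group with $D=w(D)$. Then $D$ is short.\end{Lemma}
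\begin{proof} Let $D_0$ be the intersection of the normal subgroups of $D$ with almost simple quotient. We use the following results of Nikolov and Segal, valid for any finite $d$-generator group $D$.
\begin{enumerate}[(a)]
\item If $D=D_0\langle y_1,\hdots,y_s\rangle=D'\langle y_1,\hdots,y_s\rangle$, then $D$ is generated by a set of conjugates of the $y_i$ whose size is bounded in terms of $d$ and $s$ \cite[Theorem 1.1]{NS2}.
\item If $Y$ is a symmetric generating set for $D$, then each element of $D'$ is a product of commutators $[x,y]$ with $x\in D$ and $y\in Y$, their number being bounded in terms of $|Y|$ \cite[Theorem 1.2]{NS2}.
\end{enumerate}

Our group $D$ is perfect, and $D/D_0$ is semisimple-by-soluble by Schreier's conjecture. So $D/D_0$ is semisimple, and none of its simple factors satisfies the law $w=1$. By \cite[Theorem 1.6]{LS}, the width of $w$ in a finite simple group is bounded in terms of $w$. Hence every coset of $D_0$ contains a short element, and there are short elements $y_1,\hdots,y_d$ which generate $D$ modulo $D_0$. By (a), $D$ is generated by boundedly many short elements. By (b), $D=D'$ is short.
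\end{proof}

\begin{Lemma}\label{RadLemma} Let $u$ be a non-trivial word, and let $G$ be a finite group of rank at most $r$ whose non-abelian composition factors satisfy the law $u=1$. Then the soluble radical $S$ of $G$ has bounded index.\end{Lemma}
\begin{proof} Only finitely many non-abelian finite simple groups satisfy a given non-trivial law \cite{Jo}. Each has even order, so the socle of $G/S$ has at most $r$ simple factors. Thus the socle has bounded order, and $G/S$ acts faithfully on it.
\end{proof}

\begin{Proposition}\label{RedProp} Theorem \ref{LawTheorem} implies Theorems \ref{RankTheorem} and \ref{AdelicTheorem}, and Corollary \ref{ConciseCor}.\end{Proposition}
\begin{proof} It suffices to prove the two theorems for finite groups. By \cite{NS1}, a non-commutator word has width bounded in terms of the word and the number of generators. So we may assume that $w$ is a non-trivial commutator word.

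We begin with Theorem \ref{RankTheorem}. Let $G$ be a finite group of rank at most $r$, and let $D$ be the stable term of the series $G\geq w(G)\geq w(w(G))\geq\hdots$. By Lemma \ref{StableLemma}, $D$ is short, so we may assume that $D=1$. Then every composition factor of $G$ satisfies the law $w=1$. By Lemma \ref{RadLemma}, the soluble radical $S$ has bounded index in $G$.

Let $P$ be the Fitting subgroup of $S$. Then $S/P$ is a subdirect product of soluble linear groups of degree at most $r$, so it has bounded derived length by Zassenhaus's theorem \cite[Chapter 3]{We}. For each Sylow subgroup $P_p$ of $P$, the group $w(P_p)$ is generated by $r$ values of $w$ in $P_p$, by the Burnside basis theorem. Multiplying these over the primes $p$, we obtain $r$ values of $w$ which generate $w(P)$. So $w(P)'$ is short by Lemma \ref{TrLemma}(i), and we may assume that $w(P)'=1$.

Now the series $1\le w(P)\le P\le S\le G$ has factors which are, in turn, abelian, in the variety defined by $w$, soluble of bounded derived length, and of bounded order. Composing the corresponding laws, we see that $G$ satisfies a non-trivial law depending only on $w$ and $r$. Theorem \ref{LawTheorem} completes the proof of Theorem \ref{RankTheorem}.

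We turn to Theorem \ref{AdelicTheorem}. Let $G$ be a $d$-generator subgroup of $\GL_n(\Z/m\Z)$. By Lemma \ref{StableLemma} and Theorem \ref{RankTheorem}, it is enough to find a normal subgroup $D=w(D)$, with boundedly many generators, such that $G/D$ has bounded rank.

For each prime $p$ dividing $m$, let $G_p$ be the image of $G$ in $\GL_n(\Z/p^a\Z)$, where $p^a$ is the $p$-part of $m$. Set $\Gamma_p:=G_p/O_p(G_p)$. The group $O_p(G_p)$ has rank at most $3n^2$, since the congruence subgroup of level $p$ in $\GL_n(\Z_p)$ has rank at most $2n^2$ (see \cite[Chapter 5]{DDMS}). Also, $\Gamma_p$ embeds in $\GL_n(p)$, through its action on the composition factors of $\mathbb{F}_p^n$.

Since $O_p(\Gamma_p)=1$, the theorem of Larsen and Pink \cite[Theorem 0.2]{LP} provides normal subgroups $A_p\le B_p$ of $\Gamma_p$ such that $A_p$ is an abelian $p'$-group, $B_p/A_p$ is semisimple, and $|\Gamma_p:B_p|\le J$, where $J$ depends only on $n$. The group $\Gamma_p$ permutes the at most $n$ weight spaces of $A_p$ over $\overline{\mathbb{F}}_p$. Hence $|\Gamma_p:C_{\Gamma_p}(A_p)|\le n!$.

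Let $G_1$ be the intersection of the subgroups of $G$ of index at most $n!J$. It has bounded index. Its image in $\Gamma_p$ is a normal subgroup which lies in $B_p$ and centralizes $A_p$. Let $P$ [resp. $Z$] be the set of elements of $G_1$ whose image in $\Gamma_p$ is trivial [resp. lies in $A_p$] for every $p$. Then $P$ and $Z$ are normal in $G$, the group $P$ is nilpotent of rank at most $3n^2$, and $Z/P$ is central in $G_1/P$. Moreover, $G_1/Z$ is a subdirect product of semisimple groups, so it is semisimple.

Let $H/Z$ be the product of those simple factors of $G_1/Z$ which do not satisfy the law $w=1$. By \cite{Jo}, $G_1/H$ is a product of simple groups of bounded order. As $G_1$ has boundedly many generators, $|G:H|$ is bounded, and so $H$ also has boundedly many generators. Let $D$ be the stable term of the derived series of $H$. Then $D\unlhd G$ and $H=DZ$. Since $D$ is perfect and $Z$ is soluble, each simple quotient of $D$ is a factor of $H/Z$. Thus $D=w(D)$.

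The group $H/DP$ is abelian with boundedly many generators, so $G/D$ has bounded rank. Next, choose boundedly many elements which generate $D$ modulo $D\cap Z$. They generate $D$ modulo $D\cap P$, because $D$ is perfect and $Z/P$ is central in $H/P$. Adjoining generators for $D\cap P$, we obtain a generating set for $D$ of bounded size. This proves Theorem \ref{AdelicTheorem}.

Finally, let $G$ be as in Corollary \ref{ConciseCor}. The image of $w(G)$ in each finite continuous quotient of the closure of $G$ has order at most $|G_w|^f$. These quotients separate any finite set of elements, so $|w(G)|\le|G_w|^f$.
\end{proof}

\section{Proof of Theorem \ref{LawTheorem}}
Throughout this section, $w$, $u$ and $r$ are as in Theorem \ref{LawTheorem}, and $F$ is the free group on $x_1,\hdots,x_r$. Groups act on the right. We first construct the Noetherian module mentioned in the introduction.

\begin{Lemma}\label{UnivLemma} Let $n\geq1$. There is a polynomial ring $R$ over $\Z$ in finitely many variables, and an $RF$-module $M(n)$ which is finitely generated over $R$, with the following property. Every $\Z F$-module which can be generated by $n$ elements as an abelian group is a quotient of the $\Z F$-module $M(n)$.\end{Lemma}
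\begin{proof} Let $R$ be the polynomial ring in the entries of $2r$ generic $n\times n$ matrices $X_1,Y_1,\hdots,X_r,Y_r$. Let $V$ be the smallest $R$-submodule of $R^n$ which is invariant under these matrices and contains the rows of all $X_iY_i-1$ and $Y_iX_i-1$. Set $M(n):=R^n/V$, and let $x_i$ act as $X_i$.

Let $A$ be a $\Z F$-module, with an epimorphism $\Z^n\to A$ of abelian groups. Lift the actions of $x_i$ and $x_i^{-1}$ on $A$ to integer matrices, and specialize $X_i$ and $Y_i$ to these. The kernel of the resulting map $R^n\to\Z^n\to A$ is an invariant $R$-submodule containing the given rows, so it contains $V$. The induced map $M(n)\to A$ is the required epimorphism.
\end{proof}

\begin{Lemma}\label{StructLemma} There is a normal subgroup $E$ of finite index in $F$ and an integer $c\geq 1$, depending only on $u$ and $r$, with the following property. If $\theta$ maps $F$ onto a finite group $G$ of rank at most $r$ satisfying the law $u=1$, then $\theta(E')$ is nilpotent of class at most $c$.\end{Lemma}
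\begin{proof} Set $N:=M(r)/[M(r),u(F)]$. If $N\neq0$, let $\pp$ be maximal among the annihilators in $R$ of non-zero elements of $N$. Then $\pp$ is prime, and the elements killed by $\pp$ form a non-zero $F$-invariant submodule which is torsion-free over $R/\pp$. Repeating this, and using the fact that $N$ is Noetherian, we obtain a finite $F$-invariant series in $N$. Each of its factors embeds in a finite-dimensional representation of $F$ over a field, on which $u(F)$ acts trivially.

A finitely generated linear group satisfying a non-trivial law is virtually soluble by the Tits alternative \cite{Ti}. It is therefore virtually triangularizable, by the Lie--Kolchin--Mal'cev theorem \cite[Chapter 3]{We}. Hence $[N,_bE']=0$ for some $b\geq 1$ and some normal subgroup $E$ of finite index in $F$. By Lemma \ref{RadLemma}, we may shrink $E$, independently of $\theta$, so that $\theta(E)$ is always soluble.

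Set $Q:=\theta(E')$. Every abelian normal section $A$ of $G$ is a quotient of $N$, so $[A,_bQ]=1$. In particular, the soluble group $Q$ centralizes the chief factors of $G$ below it, and so it is nilpotent, of class $e$ say. Let $h:=\lfloor e/2\rfloor+1$. Then $\gamma_h(Q)$ is abelian, so $\gamma_{h+b}(Q)=1$. Thus $e\le h+b-1$, whence $e\le2b$. We take $c:=2b$.
\end{proof}

We now fix $E$ and $c$, and set $K:=E'$. An epimorphism $\theta:F\to G$ will be called \emph{admissible} if $G$ is finite of rank at most $r$ and $\theta(K)$ is nilpotent of class at most $c$. The composite of an admissible map with a quotient map is again admissible.

The next lemma is Swan's construction \cite{Sw}, with bounds.

\begin{Lemma}\label{LinLemma} There is an integer $n$, depending only on $u$ and $r$, with the following property. For each admissible $\theta:F\to G$, there is a normal subgroup $T$ of $G$ of bounded order, and a $\Z F$-module $A$ generated by $n$ elements as an abelian group, such that
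\begin{enumerate}[(i)]
\item $[A,_{c+1}K]=0$;
\item $K\cap\ker\theta$ acts trivially on $A$; and
\item $\theta(C_K(A))\le T$.
\end{enumerate}
\end{Lemma}
\begin{proof} Set $Q:=\theta(K)$, and let $\Delta$ be the augmentation ideal of $\Z Q$. Let $T:=Q\cap(1+\Delta^{c+1})$ be the $(c+1)$-st dimension subgroup of $Q$. By Sjogren's theorem \cite{Sj}, the exponent of $T/\gamma_{c+1}(Q)=T$ is bounded in terms of $c$. Since $T$ also has bounded class and rank, it has bounded order. It is characteristic in $Q$, so it is normal in $G$.

Let $\widetilde{F}$ and $\widetilde{E}$ be the quotients of $F$ and $E$ by $K\cap\ker\theta$. We identify the image of $K$ with $Q$. Then $\widetilde{E}/Q\cong E/E'$ is free abelian, of bounded rank $s$ say. Choose $a_1,\hdots,a_s\in\widetilde{E}$ mapping to a basis, and set $H_j:=\langle Q,a_1,\hdots,a_j\rangle$. Thus $H_0=Q$, $H_s=\widetilde{E}$, and $H_{j+1}=H_j\rtimes\langle a_{j+1}\rangle$. We claim that for each $j$ there is an $H_j$-module $A_j$, generated as an abelian group by a bounded number $n_j$ of elements, with
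\begin{align*}
A_j\Delta^{c+1}=0\quad\text{and}\quad C_Q(A_j)\le T.
\end{align*}

For $j=0$, take $A_0:=\Z Q/\Delta^{c+1}$, and note that $\Delta^i/\Delta^{i+1}$ is generated by $r^i$ elements. Suppose that $A_j$ has been constructed. Write $H:=H_j$ and $a:=a_{j+1}$. Let $I$ be the annihilator of $A_j$ in $\Z H$, and let $J$ be the ideal $I+\Delta\Z H$. Then $J^{c+1}\subseteq I$. Also $J^a=J$, since $a$ acts trivially on $\Z H/\Delta\Z H$. So
\begin{align*}
A_{j+1}:=\Z H/J^{c+1}
\end{align*}
is a module for $H\rtimes\langle a\rangle$, where $H$ acts by right multiplication and $a$ acts by conjugation. It is killed by $\Delta^{c+1}$. If $q\in Q$ acts trivially on it, then $q-1\in J^{c+1}\subseteq I$, so $q\in T$.

It remains to bound the number of generators of $A_{j+1}$. For $i\le j$, each of $a_i$ and $a_i^{-1}$ satisfies a monic integer polynomial of degree $n_j$ modulo $I$, by the Cayley--Hamilton theorem. So it satisfies one of degree $n_j(c+1)$ modulo $J^{c+1}$. Hence $A_{j+1}$ is spanned by the products $ba_1^{t_1}\cdots a_j^{t_j}$, where $|t_i|<n_j(c+1)$, and $b$ runs over $n_0$ elements spanning $\Z Q$ modulo $\Delta^{c+1}$. This proves the claim.

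Finally, let $A$ be the $\widetilde{F}$-module induced from $A_s$. As $Q$ is normal in $\widetilde{F}$ and $|F:E|$ is bounded, $A$ has the required properties.
\end{proof}

We will need the Nullstellensatz with nilpotents of D. Eisenbud and M. Hochster \cite{EH}. We recall its proof in the case that we use.

\begin{Lemma}\label{EHLemma} Let $N$ be a finitely generated module over a finitely generated commutative ring $R$. Then there is an $i\geq1$ with $\bigcap_{\mm}\mm^iN=0$, where $\mm$ runs over the maximal ideals of $R$.\end{Lemma}
\begin{proof} By primary decomposition, we may assume that there is a prime $\pp$ such that $\pp^iN=0$ and the elements of $R\setminus\pp$ act injectively on $N$. After inverting one such element, we may assume that $R/\pp$ is regular and that each $N_a:=\pp^aN/\pp^{a+1}N$ is free over $R/\pp$.

Let $0\neq v\in N$, and suppose that $v\in\pp^aN\setminus\pp^{a+1}N$. Since $R$ is a Jacobson ring, there is a maximal ideal $\mm\supseteq\pp$ such that $v$ has non-zero image in $N_a/\mm N_a$. Localize at $\mm$, and let $I$ be the ideal generated by lifts of a regular system of parameters of $R/\pp$. These lifts form a regular sequence on each non-zero $N_b$, so the $\pp$-adic filtration of $N/IN$ has factors $N_b/\mm N_b$. Thus $v\notin IN$. Since $\mm=I+\pp$, we have $\mm^iN\subseteq IN$, and the result follows.
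\end{proof}

Suppose that $w$ involves $k$ variables. For $\mathbf{g}\in F^k$ and $\mathbf{q}\in K^k$, set
\begin{align*}
\delta(\mathbf{g},\mathbf{q}):=w(g_1,\hdots,g_k)^{-1}w(g_1q_1,\hdots,g_kq_k).
\end{align*}
The set $\mathcal{D}$ of all these elements is a normal subset of $F$ contained in $K$. The next lemma is the heart of the argument. It says that once $\mathcal{D}$ is factored out, the $w$-values behave as they do in a virtually nilpotent group.

\begin{Lemma}\label{MargLemma} Let $R$ be a polynomial ring over $\Z$ in finitely many variables, and let $N$ be an $RF$-module which is finitely generated over $R$. Suppose that $\mathcal{D}$ acts trivially on $N$, and that $[N,_{c+1}K]=0$. Then $w(F)\cap\gamma_j(E)$ acts trivially on $N$ for some $j\geq2$.\end{Lemma}
\begin{proof} Let $i$ be as in Lemma \ref{EHLemma}. If $R$ has $h$ variables, then each maximal ideal $\mm$ of $R$ has finite index and is generated by $h+1$ elements. So there is an $\ell\geq1$, independent of $\mm$, such that the finite $R$-module $B:=N/\mm^iN$ has length at most $\ell$. It suffices to show that $w(F)\cap\gamma_{\ell+1}(E)$ acts trivially on each such $B$.

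Let $p$ be the characteristic of $R/\mm$, and use bars to denote images in $\mathrm{Aut}_R(B)$. Then $B$ is a $p$-group, and so is $\overline{K}$, because $[B,_{c+1}K]=0$. If $P$ is any $p$-subgroup of $\mathrm{Aut}_R(B)$, then the $R$-submodules $[B,_aP]$ decrease strictly until they reach $0$. So $[B,_\ell P]=0$, and $P$ has class at most $\ell$.

Choose a subgroup $S$ of $\overline{F}$ minimal subject to $S\overline{K}=\overline{F}$, and set $S_1:=S\cap\overline{E}$. Then $S\cap\overline{K}$ lies in the Frattini subgroup of $S$. Since $S_1\unlhd S$ and $S_1'\le S\cap\overline{K}$, Gasch\"utz's theorem shows that $S_1$ is nilpotent. Its Hall $p'$-subgroup is abelian, as $S_1'$ is a $p$-group. Therefore
\begin{align}\label{Class}
\gamma_{\ell+1}(S_1)=1.
\end{align}

Now define a homomorphism $\varphi:F\to S$ by sending each free generator $x_a$ to an element of $S\cap\overline{x_a}\,\overline{K}$. Then $\varphi(g)\in\overline{g}\,\overline{K}$ for all $g\in F$. Since $\mathcal{D}$ acts trivially on $B$, it follows that
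\begin{align*}
\varphi(w(g_1,\hdots,g_k))=w(\varphi(g_1),\hdots,\varphi(g_k))=w(\overline{g_1},\hdots,\overline{g_k})
\end{align*}
for all $g_1,\hdots,g_k\in F$. Hence $\varphi(v)=\overline{v}$ for every $v\in w(F)$. But $\varphi(E)\le S_1$, so $\varphi$ kills $\gamma_{\ell+1}(E)$ by (\ref{Class}). This completes the proof.
\end{proof}

Our last lemma shows that finitely many elements of $\mathcal{D}$ can be factored out at bounded cost.

\begin{Lemma}\label{ShortLemma} Let $s$ be a positive integer, let $Y$ be a subset of $\mathcal{D}$ of size at most $s$, and let $\theta:F\to G$ be admissible. Then $\theta(Y)$ is contained in a short normal subgroup $L$ of $G$.\end{Lemma}
\begin{proof} Set $Q:=\theta(K)$. For each $y=\delta(\mathbf{g},\mathbf{q})$ in $Y$ and each $t\geq0$, define
\begin{align*}
\psi_y(t):=\theta\bigl(\delta(\mathbf{g},(q_1^t,\hdots,q_k^t))\bigr)\in G_w^{\ast2}.
\end{align*}
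Let $L\le Q$ be the normal closure in $G$ of all the $\psi_y(t)$. It contains $\theta(y)=\psi_y(1)$ for every $y\in Y$.

Collecting the $g_i$ to the left, we see that $\psi_y(t)=z_1^t\cdots z_m^t$ for certain $z_1,\hdots,z_m\in Q$ which do not depend on $t$. By the Hall--Petrescu formula \cite[Appendix A]{DDMS}, there are elements $b_{y,1},\hdots,b_{y,c}$ of $Q$ with
\begin{align}\label{HP}
\psi_y(t)=b_{y,1}^{\,t}\,b_{y,2}^{\binom{t}{2}}\cdots b_{y,c}^{\binom{t}{c}}\quad\text{for all }t\geq0.
\end{align}
Taking $t=1,\hdots,c$ in turn, we see that $b_{y,i}$ is a word of bounded length in $\psi_y(1),\hdots,\psi_y(i)$. So the $b_{y,i}$ are short, and $L$ is their normal closure.

We claim that $L$ is generated by the conjugates of the $b_{y,i}$ under the words of length at most $r$ in $\theta(x_1),\hdots,\theta(x_r)$. Since $L$ is nilpotent, it is enough to check this in $L/L'L^p$ for each prime $p$. This is a vector space of dimension at most $r$. The span of the conjugates under the words of length at most $a$ increases strictly with $a$ until it is $G$-invariant, and then it is the whole space. The claim follows. By Lemma \ref{TrLemma}(i), $L'$ is short.

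It remains to show that each power of $b_{y,i}$ is congruent modulo $L'$ to a short element. We work in $L/L'$, written additively, and drop the subscript $y$. Let $\nabla\psi(t):=\psi(t+1)-\psi(t)$. By (\ref{HP}), for all $\lambda\geq0$ we have
\begin{align*}
\nabla^{i-1}\psi(\lambda)-\nabla^{i-1}\psi(0)=\lambda b_i+\sum_{h>i}\binom{\lambda}{h-i+1}b_h.
\end{align*}
The left hand side is a sum of $2^i$ terms of the form $\pm\psi(t)$. The assertion now follows by downward induction on $i$.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{LawTheorem}] Let $n$ be as in Lemma \ref{LinLemma}, and let $M:=M(n)$. Since $M$ is a Noetherian $R$-module, there is a finite subset $Y$ of $\mathcal{D}$ such that
\begin{align}\label{Noeth}
[M,\langle\mathcal{D}\rangle]=\sum_{y\in\mathcal{D}}M(y-1)=\sum_{y\in Y}M(y-1).
\end{align}
Set $N:=M/([M,\langle\mathcal{D}\rangle]+[M,_{c+1}K])$. By Lemma \ref{MargLemma}, there is a $j\geq2$ such that $W:=w(F)\cap\gamma_j(E)$ acts trivially on $N$. Note that $W\le K$. The group $F/\gamma_j(E)$ is finitely generated and virtually nilpotent, so $w$ has finite width in it by \cite{Ro}, say $f$. Thus
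\begin{align}\label{Rom}
w(F)=F_w^{\ast f}\,W.
\end{align}
The choices of $Y$, $j$ and $f$ depend only on $w$, $u$ and $r$.

Now let $G$ be a finite group of rank at most $r$ satisfying the law $u=1$, and let $\theta:F\to G$ be an epimorphism. By Lemma \ref{StructLemma}, $\theta$ is admissible. By Lemma \ref{ShortLemma}, we may factor out a short normal subgroup and assume that $\theta(Y)=1$.

Let $A$ and $T$ be as in Lemma \ref{LinLemma}. Then $A$ is a quotient of $M$ by Lemma \ref{UnivLemma}. Moreover, $Y$ acts trivially on $A$, and $[A,_{c+1}K]=0$. So $A$ is a quotient of $N$, by (\ref{Noeth}). It follows that $W\le C_K(A)$, whence $\theta(W)\le T$. By (\ref{Rom}), $w$ has width at most $f$ in $G/T$. Since $|T|$ is bounded, Lemma \ref{TrLemma}(ii) shows that $w$ has bounded width in $G$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

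\bibitem{EH} D. Eisenbud and M. Hochster, A Nullstellensatz with nilpotents and Zariski's main lemma on holomorphic functions, \emph{J. Algebra} \textbf{58} (1979), 157--161.

\bibitem{GT} R. M. Guralnick and G. Tracey, On the generalized Fitting height and insoluble length of finite groups, \emph{Bull. Lond. Math. Soc.} \textbf{52} (2020), 924--931.

\bibitem{JZ} A. Jaikin-Zapirain, On the verbal width of finitely generated pro-$p$ groups, \emph{Rev. Mat. Iberoam.} \textbf{24} (2008), 617--630.

\bibitem{Jo} G. A. Jones, Varieties and simple groups, \emph{J. Austral. Math. Soc.} \textbf{17} (1974), 163--173.

\bibitem{LP} M. J. Larsen and R. Pink, Finite subgroups of algebraic groups, \emph{J. Amer. Math. Soc.} \textbf{24} (2011), 1105--1158.

\bibitem{LS} M. W. Liebeck and A. Shalev, Diameters of finite simple groups: sharp bounds and applications, \emph{Ann. of Math.} \textbf{154} (2001), 383--406.

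\bibitem{Ni} N. Nikolov, Algebraic properties of profinite groups, arXiv:1108.5130.

\bibitem{NS1} N. Nikolov and D. Segal, Powers in finite groups, \emph{Groups Geom. Dyn.} \textbf{5} (2011), 501--507.

\bibitem{NS2} N. Nikolov and D. Segal, Generators and commutators in finite groups; abstract quotients of compact groups, \emph{Invent. Math.} \textbf{190} (2012), 513--602.

\bibitem{Ro} V. A. Roman'kov, Width of verbal subgroups in solvable groups, \emph{Algebra and Logic} \textbf{21} (1982), 41--49.

\bibitem{Se} D. Segal, \emph{Words: notes on verbal width in groups}, London Math. Soc. Lecture Note Ser. 361, Cambridge University Press, 2009.

\bibitem{Se2} D. Segal, On verbal subgroups of adelic groups, \emph{J. Algebra} \textbf{326} (2011), 227--237.

\bibitem{Sj} J. A. Sjogren, Dimension and lower central subgroups, \emph{J. Pure Appl. Algebra} \textbf{14} (1979), 175--194.

\bibitem{Sw} R. G. Swan, Representations of polycyclic groups, \emph{Proc. Amer. Math. Soc.} \textbf{18} (1967), 573--574.

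\bibitem{Ti} J. Tits, Free subgroups in linear groups, \emph{J. Algebra} \textbf{20} (1972), 250--270.

\bibitem{We} B. A. F. Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.

\end{thebibliography}
\end{document}
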